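# Relative Hyperbolicity and Negative Immersions Using $L^2$-Cocycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wise conjectured that a finite 2-complex with negative immersions has a hyperbolic fundamental group. This is known for one-relator complexes, and Ta Shma recently verified it when the negative immersions come from alternating bislim structures.

We prove a structure theorem which implies the conjecture: every finitely generated locally indicable group of finite cohomological dimension is hyperbolic relative to its maximal non-cyclic subgroups with vanishing first $L^2$-Betti number. If there are no such subgroups, the group is hyperbolic and all of its finitely generated subgroups are quasiconvex. We do not assume a finite presentation, residual finiteness or a hierarchy.

## 1 Introduction

Wise introduced nonpositive and negative immersions as curvature conditions that control the subgroups of a group [Wis04, Wis22]. They only restrict Euler characteristics, and it has been unclear whether they have any consequence for large-scale geometry. We show that they do, and that the reason is group theoretic. In a locally indicable group of finite dimension, all failure of hyperbolicity is confined to subgroups whose first $L^2$-Betti number vanishes.

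### 1.1 Negative immersions

Complexes and maps are combinatorial. An edge of a 2-complex is **internal** if the attaching maps of the 2-cells traverse it at least twice in total.

**Definition 1.1.** A finite connected 2-complex $X$ has **negative immersions** if every finite connected $Y$ which immerses in $X$ and has only internal edges is simply connected, is homotopy equivalent to a circle, or satisfies $\chi(Y)<0$.

Several definitions are in use, and we have chosen a weak one. Wise's definition, as stated in [TS26, Section 5.2], requires $\chi(Y)\le -c\cdot\#\text{2-cells}(Y)$ for a fixed $c>0$, unless $Y$ is a point. Louder and Wilton [LW22] require $\chi(Y)<0$ unless $Y$ Nielsen reduces to a graph. Each of these implies Definition 1.1.

**Conjecture 1.2** (Wise, [Wis04, Conjecture 14.2]). *If $X$ has negative immersions, then $\pi_1X$ is hyperbolic.*

These groups were also expected to be **locally quasiconvex**, meaning that every finitely generated subgroup is quasiconvex. See [AW23], and see [Wil22, Conjecture 12.9] for a version with a stronger hypothesis.

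### 1.2 Locally indicable groups and rigid subgroups

A group is **locally indicable** if each nontrivial finitely generated subgroup maps onto $\mathbb Z$. Fundamental groups of complexes with nonpositive immersions are examples [Wis22].

**Definition 1.3.** A group $P$ is **rigid** if it is not cyclic and $b_1^{(2)}(P)=0$.

Thus $\mathbb Z^2$, the Baumslag–Solitar groups and the groups $F_n\rtimes\mathbb Z$ with $n\geq1$ are rigid.

A graph is **fine** if each edge lies on finitely many circuits of each length. Following Bowditch [Bow12], $G$ is **hyperbolic relative to** a family of finitely generated subgroups if it acts on a connected fine hyperbolic graph, with finitely many orbits of edges and finite edge stabilizers, so that the family consists of the infinite vertex stabilizers.

### 1.3 Previous partial results

Linton proved that one-relator groups with negative immersions are hyperbolic [Lin25a] and locally quasiconvex [Lin25b]. The latter paper also shows that finitely generated mapping tori of free groups are hyperbolic relative to a canonical family of sub-mapping tori, and this is the closest precedent for Theorem 1.4 below. The preprint [Ope26] proves that one-relator groups without Baumslag–Solitar subgroups are hyperbolic. For several relators, Ta Shma [TS26, Section 5.3] proved Conjecture 1.2 whenever negative immersions is certified by alternating bislim structures.

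On the side of $L^2$-invariants, Peterson and Thom [PT11] showed that the subgroups on which an $L^2$-cocycle vanishes have a malnormality property. Osin [Osi15] proved that finitely presented, virtually indicable groups with $b_1^{(2)}>0$ are acylindrically hyperbolic.

### 1.4 New results

**Theorem 1.4.** *Let $G$ be a finitely generated locally indicable group of finite cohomological dimension. Every rigid subgroup of $G$ lies in a unique maximal rigid subgroup. The maximal rigid subgroups are finitely generated and form finitely many conjugacy classes, and $G$ is hyperbolic relative to them.*

**Theorem 1.5.** *If, in addition, $G$ has no finitely generated rigid subgroup, then $G$ is hyperbolic and locally quasiconvex.*

**Theorem 1.6.** *If $X$ has negative immersions, then $\pi_1X$ is hyperbolic and locally quasiconvex. In particular, Conjecture 1.2 holds.*

**Corollary 1.7.** *If $G$ is as in Theorem 1.4 and $b_1^{(2)}(G)>0$, then $G$ is hyperbolic relative to a family of proper subgroups. This applies to $\pi_1X$ for every finite connected 2-complex $X$ with nonpositive immersions and $\chi(X)<0$.*

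The geometric statements come from an inequality which counts 2-cells (Theorem 5.1). A 2-chain defines an intersection form on the $L^2$-cocycles of $G$, and this form has small rank when the chain has a short boundary. We show that the form detects every 2-cycle which does not come from rigid subgroups, and that it does so with a linear bound on rank.

Finite dimension is used only in Lemmas 3.3 and 3.4. We do not know whether this hypothesis can be removed.

### 1.5 Organization

Section 2 proves an induction principle for the division ring of a locally indicable group. Section 3 uses it to describe homology relative to the rigid subgroups, and Section 4 deduces the finiteness statements of Theorem 1.4. Section 5 proves the counting inequality. Theorems 1.4 and 1.5 are completed in Section 6, and Section 7 treats immersions.

## 2 Division rings and flat modules

### 2.1 Background

Let $G$ be a countable locally indicable group and let $R=\mathbb CG$. Modules are left $R$-modules. Unadorned tensor products are over $\mathbb C$, with the diagonal action, and $H_n(M)$ stands for $H_n(G;M)$. A module $M$ is flat exactly when $H_n(V\otimes M)=0$ for all $V$ and all $n\ge1$. Tensoring with any module preserves flatness and freeness.

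We use two known results.

**(D1)** (Jaikin-Zapirain and López-Álvarez [JLA20].) The division closure $\mathcal D$ of $R$ in the algebra of affiliated operators of $G$ is a division ring. For $H\le G$ let $\mathcal D_H$ be the division subring generated by $\mathbb CH$. Then
$$b_1^{(2)}(H)=\dim_{\mathcal D}\operatorname{Tor}_1^{\mathbb CH}(\mathcal D,\mathbb C).$$
If $H=N\rtimes\langle t\rangle$ with $t\ne1$, then $\mathcal D_H$ is the two-sided Ore ring of fractions of the skew Laurent polynomial ring $\mathcal D_N[t^{\pm1}]$.

**(D2)** (Gräter [Grä20, Theorem 8.1 and Corollary 8.3]; see [JL25, Section 2].) Fix a Conradian left order on $G$, and let $\Lambda\subseteq\mathbb C^G$ be the module of functions with well-ordered support. The action of $R$ on $\Lambda$ extends to an action of $\mathcal D$.

A **$\mathcal D$-space** is a left $\mathcal D$-module, viewed as an $R$-module. Put
$$L(M)=\mathcal D\otimes_RM,\qquad L_n(M)=\operatorname{Tor}_n^R(\mathcal D,M).$$
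The map $g\mapsto g^{-1}$ extends to a $\mathbb C$-linear anti-automorphism of $\mathcal D$, so $L_n(M)\cong H_n(\mathcal D\otimes M)$.

Let $\phi:H\to\mathbb Z$ be nonzero, with kernel $N$. By (D1), each $d\in\mathcal D_H$ has a Laurent expansion $\sum_jd_j$. Its **component** $d_j$ lies in $\mathcal D_N\cdot\phi^{-1}(j)$ and vanishes for $j\ll0$. These expansions are compatible with restriction to subgroups.

### 2.2 Complexity

The following is a variant of the complexity of Dicks, Herbera and Sánchez [DHS04].

**Definition 2.1.** Let $\alpha$ be an ordinal. Recursively, $d\in\mathcal D$ has **complexity at most $\alpha$** if $d=d'g$, where $g\in G$ and $d'\in\mathcal D_A$ for a finitely generated $A\le G$ with the following property: for every nonzero $\phi:A\to\mathbb Z$, each component of $d'$ has complexity at most $\beta$ for some $\beta<\alpha$. The least such $\alpha$ is $\tau(d)$. If $\alpha=\tau(d)$, we call $A$ a **source** of $d'$.

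Scalars have complexity $0$, and $\tau(gdh)=\tau(d)$ for $g,h\in G$. We write $\oplus$ for the natural sum of ordinals.

**Lemma 2.2.** *Every element of $\mathcal D$ has a complexity.*

*Proof.* It suffices to show that the elements having a complexity are closed under sums, products and inverses. If $H$ is finitely generated, an element of $\mathcal D_H$ has a complexity as soon as all its components do, for all nonzero $\phi:H\to\mathbb Z$.

For $d+e$, induct on $\tau(d)\oplus\tau(e)$. After a right translation, $d$ has a source $A$, and $e=e'g$ where $e'$ has a source $A'$. Let $\phi\neq0$ be defined on $\langle A,A',g\rangle$. If $\phi$ is nonzero on $A$ or on $A'$, induction applies to each $d_j+e_j$. Otherwise $\phi(g)\ne0$, and the components of $d+e$ are $d$, $e$ and $0$.

For $de$, use the same induction. Moving a group element from $d$ to $e$ and translating, we may assume that $d$ and $e$ have sources $A$ and $A'$. For $\phi\ne0$ on $\langle A,A'\rangle$, each component of $de$ is a finite sum of products $d_ke_l$, and induction applies to these.

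For $d^{-1}$, induct on $\tau(d)$ and assume that $d$ has a source. The components of $d^{-1}$ are polynomials in the components of $d$ and the inverse of the lowest nonzero one. ∎

### 2.3 Homogeneous bimodules

For a module $V$ let $T(V)=L(V\otimes\mathcal D)$. We write $a[v]b$ for $a\otimes v\otimes b$. Thus $T(V)$ is the $\mathcal D$-bimodule generated by symbols $[v]$, which are $\mathbb C$-linear in $v$ and satisfy $g[v]g^{-1}=[gv]$.

**Definition 2.3.** A sub-bimodule $J\subseteq T(V)$ is **homogeneous** if the following holds for each finitely generated subgroup $N\rtimes\langle t\rangle$ of $G$ with $t\neq1$. Whenever a finite sum $\sum_jw_j$ with $w_j\in\mathcal D_N[V]\mathcal D_Nt^j$ lies in $J$, every $w_j$ lies in $J$.

**Lemma 2.4.** *A homogeneous sub-bimodule $J$ is generated by $J\cap[V]$.*

*Proof.* Let $J'$ be the sub-bimodule generated by $J\cap[V]$, and let $x=\sum_ia_i[v_i]b_i\in J$. We prove $x\in J'$ by induction on $\bigoplus_i\omega^{\tau(a_i)\oplus\tau(b_i)}$. This ordinal drops when a term is deleted, or is replaced by finitely many terms with smaller exponents.

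We may assume that $a_i$ has a source $A_i$, and that $b_i=b_i'g_i$ where $b_i'$ has a source $A_i'$. Translating $x$, we may also assume $g_1=1$. Let $H$ be generated by all the $A_i$, $A_i'$ and $g_i$. If $H=1$ then $x\in J\cap[V]$. Otherwise choose a surjection $\phi:H\to\mathbb Z$, and put
$$x_m=\sum_i\sum_{k+l=m}(a_i)_k[v_i](b_i)_l.$$
Each sum is finite, and $x_m=0$ for $m\ll0$.

The expression for $x_m$ has a smaller ordinal than the one for $x$. Indeed, if $\phi$ is nonzero on $A_i$ or $A_i'$, the $i$-th term contributes only terms with smaller exponents. Any other term appears unchanged in $x_{\phi(g_i)}$ and nowhere else. If all terms are of this second kind, then $\phi(g_i)\ne\phi(g_1)$ for some $i$, so every $x_m$ has fewer terms than $x$.

Choose nonzero Laurent polynomials $c,d\in\mathcal D_N[t^{\pm1}]$, where $N=\ker\phi$ and $\phi(t)=1$, such that all $ca_i$ and $b_id$ are Laurent polynomials. Then $cxd$ is the finite sum of the elements
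$$w_j=\sum_i\sum_{k+l=j}(ca_i)_k[v_i](b_id)_l=\sum_{k+m+l=j}c_kx_md_l.$$
By homogeneity all $w_j$ lie in $J$. The lowest components of $c$ and $d$ are invertible, so induction on $m$ gives $x_m\in J$. The main induction now gives $x_m\in J'$. Hence $cxd\in J'$, and so $x\in J'$. ∎

### 2.4 Flat modules

Jaikin-Zapirain and Linton [JL25, Section 5] proved that $V\otimes\mathcal D$ is torsion-free and used this to construct flat modules. We need the following stronger statements.

**Proposition 2.5.**

1. *If a family of maps $V\to V_k$ is jointly injective, so is the family $T(V)\to T(V_k)$.*
2. *The map $V\otimes W\to L(V\otimes W)$ is injective for every $\mathcal D$-space $W$.*
3. *$L(W)=W$ for every $\mathcal D$-space $W$. In particular, $R$-linear maps between $\mathcal D$-spaces are $\mathcal D$-linear.*

*Proof.* For a linear functional $\lambda$ on $V$, let $[v]$ act on $\Lambda$ as pointwise multiplication by $g\mapsto\lambda(g^{-1}v)$. By (D2), this defines a bimodule map $\theta_\lambda:T(V)\to\operatorname{End}_{\mathbb C}(\Lambda)$.

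Its kernel is homogeneous. To see this, let $p_{Ng}$ be the projection of $\Lambda$ to the coset $Ng$. It commutes with $\mathbb CN$, hence with $\mathcal D_N$, and with all multiplication operators. For $w=\sum w_j$ as in Definition 2.3, it follows that
$$p_{Nt^jg}\,\theta_\lambda(w)\,p_{Ng}=p_{Nt^jg}\,\theta_\lambda(w_j)$$
for all $g$. So $\theta_\lambda(w)=0$ implies $\theta_\lambda(w_j)=0$.

By Lemma 2.4, $\bigcap_\lambda\ker\theta_\lambda=0$ whenever the functionals $\lambda$ separate the points of $V$. Taking the functionals which factor through some $V_k$ proves (1).

For (2) and (3) we may assume $W=\mathcal D$. Suppose $\sum_i[v_i]b_i=0$ with the $v_i$ linearly independent. Applying all the $\theta_\lambda$ to the delta function $\delta_1\in\Lambda$ gives $\sum_i(b_i\delta_1)(g)v_i=0$ for every $g$. Hence $b_i\delta_1=0$ and $b_i=0$, which proves (2). Finally, for $V=\mathbb C$ the injective map $\theta_{\mathrm{id}}$ factors through the multiplication $\mathcal D\otimes_R\mathcal D\to\mathcal D$. This proves (3). ∎

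**Corollary 2.6.** *The module $\mathcal D\otimes\mathcal D$ is flat. If $M$ is a submodule of a $\mathcal D$-space and $M\otimes\mathcal D$ is flat, then $M\otimes(\mathcal D/R)$ is flat.*

*Proof.* By Proposition 2.5(1), the functor $T(V)=H_0(\mathcal D\otimes V\otimes\mathcal D)$ is exact. For the second claim, $H_1(V\otimes M\otimes\mathcal D/R)$ is the kernel of $V\otimes M\to L(V\otimes M)$. It vanishes because $V\otimes M$ embeds in a $\mathcal D$-space, by Proposition 2.5(2). ∎

## 3 The universal affine module

From here through Section 6, $G\ne1$ is as in Theorem 1.4. We collect all $\mathcal D$-valued cocycles of $G$ in one module, and find the rigid subgroups as stabilizers of special points in it. For free groups, related uses of $\mathcal D$-torsion-free modules appear in [Jai24].

### 3.1 Grouplike elements

Let $\epsilon:M\to\mathbb C$ be a surjection of modules with kernel $M_0$. Let $\widehat M$ be the pushout of $M\leftarrow M_0\to L(M_0)$. By Proposition 2.5(3) it has the following **extension property**. A map $M\to M'$ which sends $M_0$ into a $\mathcal D$-space $W\subseteq M'$ has a unique extension to $\widehat M$ which sends $L(M_0)$ into $W$.

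Let $I$ be the augmentation ideal of $R$, and put
$$E=\widehat R,\qquad F=\widehat{E\otimes E}.$$
Then $R\subseteq E$, and $E_0=L(I)$ is a finite-dimensional $\mathcal D$-space. Since $L_1(E_0)=0$ and the connecting map $L_1(\mathbb C)\to L(E_0)=L(I)$ is injective, we have
$$L_1(E)=0.\tag{3.1}$$

The module $(E\otimes E)_0$ has the submodule $E_0\otimes E_0$, with quotient the $\mathcal D$-space $E_0\oplus E_0$. So Proposition 2.5 and Corollary 2.6 give an exact sequence
$$0\to E\otimes E\to F\to Q\to0,\qquad Q=(\mathcal D/R)\otimes_R(E_0\otimes E_0).$$
Since $E_0\otimes E_0$ is flat, it is a direct limit of free modules by Lazard's theorem. Therefore
$$Q\text{ is a direct limit of direct sums of copies of }\mathcal D/R.\tag{3.2}$$
In particular $\mathcal D\otimes Q$ is flat.

The extension property gives $\Delta:E\to F$ with $\Delta(1)=1\otimes1$. It also extends $\epsilon\otimes\mathrm{id}$ and $\mathrm{id}\otimes\epsilon$ to maps $F\to E$, and shows that both are left inverses of $\Delta$.

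**Definition 3.1.** A nonzero $x\in E$ is **grouplike** if $\Delta x=x\otimes x$. We denote the $G$-set of grouplike elements by $\Gamma$.

Note that $G\subseteq\Gamma$, and that $\epsilon=1$ on $\Gamma$.

**Lemma 3.2.** *The set $\Gamma$ is a $\mathbb C$-basis of $\Delta^{-1}(E\otimes E)$.*

*Proof.* Write $E'=\Delta^{-1}(E\otimes E)$. This is the kernel of the induced map $\bar\Delta:E\to Q$. We first show that $\Delta E'\subseteq E'\otimes E$.

The map $E\otimes E\to L(Q\otimes E)$ induced by $\bar\Delta\otimes\mathrm{id}$ extends to $F$. Its composite with $\Delta$ kills $1$, so it is zero. Hence, for $e\in E'$, the element $y=(\bar\Delta\otimes\mathrm{id})\Delta e$ vanishes in $L(Q\otimes E)$. Also $(\mathrm{id}\otimes\epsilon)y=\bar\Delta e=0$, so $y\in Q\otimes E_0$. Both maps in
$$Q\otimes E_0\to L(Q\otimes E_0)\to L(Q\otimes E)$$
are injective, by Proposition 2.5(2) and because $L_1(Q)=0$. So $y=0$, as required.

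Next we use an analogue of the algebra of Dirichlet functions (compare [BK15]):
$$\mathcal A=\{f\in\mathbb C^G: gf-f\in\Lambda\text{ for all }g\in G\}.$$
Since $\Lambda$ is an ideal for pointwise multiplication, $\mathcal A$ is a subalgebra of $\mathbb C^G$. It is closed under composition with arbitrary functions $\mathbb C\to\mathbb C$, so it is von Neumann regular. Each $f\in\mathcal A$ determines a unique module map $\tilde f:E\to\mathbb C^G$ with $\tilde f(1)=f$ and $\tilde f(E_0)\subseteq\Lambda$. Put $\langle f,e\rangle=\tilde f(e)(1)$.

This pairing embeds $E$ in $\mathcal A^*$. Indeed, the constant function $1$ gives $\epsilon$. Given $0\ne e\in E_0$, choose a $\mathcal D$-linear map $E_0\to\Lambda$ sending $e$ to $\delta_1$. It extends to a module map $E\to\mathbb C^G$, because such maps correspond to linear functionals. The extension has the form $\tilde f$, and $\langle f,e\rangle=1$.

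For $f,f'\in\mathcal A$, the map $e\otimes e'\mapsto\tilde f(e)\tilde f'(e')$ sends $(E\otimes E)_0$ into $\Lambda$, so it extends to $F$. By uniqueness its composite with $\Delta$ is $\widetilde{ff'}$. Now let $e\in E'$, and write $\Delta e=\sum_ie_i\otimes e_i'$ with $e_i\in E'$ and the $e_i'$ linearly independent. Then
$$\langle ff',e\rangle=\sum_i\langle f,e_i\rangle\langle f',e_i'\rangle.$$
Thus $E'$ is an $\mathcal A$-submodule of $\mathcal A^*$, and $\mathcal Ae$ is the span of the $e_i$.

Finite-dimensional quotients of $\mathcal A$ are products of copies of $\mathbb C$, so $E'$ is spanned by common eigenvectors of $\mathcal A$. For such an eigenvector $x$ we have $\Delta x=x\otimes x'$ for some $x'$. Applying $\epsilon\otimes\mathrm{id}$ gives $x=\epsilon(x)x'$, so $x'$ is grouplike. Finally, distinct grouplike elements are distinct characters of $\mathcal A$, so they are linearly independent. ∎

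### 3.2 Homology relative to the stabilizers

Put
$$B=\mathbb C\Gamma\cap E_0,\qquad S=E/\mathbb C\Gamma=E_0/B.$$
By Lemma 3.2, $S$ is a submodule of $Q$.

Nonzero vectors of $E_0$ have trivial stabilizers. So the stabilizer $G_x$ of $x\in\Gamma$ acts freely on the basis $\{y-x:y\in\Gamma,\ y\ne x\}$ of $B$. It follows that
$$B\text{ is free over each }\mathbb CG_x,\quad\text{and}\quad\mathbb C\Gamma\otimes B\text{ is free over }R.\tag{3.3}$$

**Lemma 3.3.** *The module $\mathcal D\otimes B$ is flat.*

*Proof.* Since $\mathcal D\otimes E_0$ and $\mathcal D\otimes Q$ are flat, for $n\ge1$ there are isomorphisms
$$L_n(V\otimes B)\cong L_{n+1}(V\otimes S)\cong L_{n+2}(V\otimes Q/S),$$
natural in $V$. We prove that these groups vanish by descending induction on $n$. The induction starts because $G$ has finite dimension.

If $L_{n+1}(U\otimes B)=0$ for all $U$, then $L_{n+2}(U\otimes\mathbb C\Gamma)\to L_{n+2}(U)$ is onto for all $U$. Taking $U=V\otimes Q/S$ shows that $L_n(V\otimes\mathbb C\Gamma\otimes B)\to L_n(V\otimes B)$ is onto. The first of these groups is zero by (3.3). ∎

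**Lemma 3.4.** *For every $V$ we have $H_n(V\otimes B)=0$ for $n\ge2$, and $H_1(V\otimes E\otimes B)=0$.*

*Proof.* By Lemma 3.3, Corollary 2.6 and (3.2), both $E_0\otimes B$ and $Q\otimes B$ are flat. Together with (3.3), this gives for $n\ge1$
$$H_n(V\otimes E\otimes B)\hookrightarrow H_n(V\otimes S\otimes B)\cong H_{n+1}(V\otimes Q/S\otimes B).$$
For $n\ge2$, the group on the left maps onto $H_n(V\otimes B)$. Both claims follow by descending induction on $n$. ∎

**Lemma 3.5.** *The module $\mathcal D\otimes S$ is flat, and $\Gamma$ is countable.*

*Proof.* Since $\mathcal D\otimes B$ and $\mathcal D\otimes E_0$ are flat, the maps $L_2(U\otimes\mathbb C\Gamma)\to L_2(U\otimes E)\to L_2(U)$ are isomorphisms for every $U$. Using $L_1(V\otimes S)\cong L_2(V\otimes Q/S)$, we get
$$L_1(V\otimes S\otimes\mathbb C\Gamma)\cong L_1(V\otimes S\otimes E)\cong L_1(V\otimes S).\tag{3.4}$$

We first show that $L(\mathbb C\Gamma)\to L(E)$ is injective. Write $\mathbb C\Gamma=M\oplus M'$, where $M$ is spanned by the free orbits and $M'$ by the other orbits. Then $L(M')=0$. Let $u\in L(M)$ vanish in $L(E)$, and consider $\Delta u\in L(M\otimes M)$. It vanishes in $L(F)$, and therefore in $L(E\otimes E)$, since $L_1(Q)=0$. So its image in $L(\mathbb C\Gamma\otimes E)$ comes from $L_1(S\otimes E)$. By (3.4), that group is
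$$L_1(S\otimes\mathbb C\Gamma)=L_1(S\otimes M').$$
Hence the image of $\Delta u$ comes from $L(\mathbb C\Gamma\otimes M')$.

Now project the first tensor factor to $M$. As $M$ is free, the map
$$L(M\otimes M)\oplus L(M\otimes M')\to L(M\otimes E)$$
is injective. So $\Delta u=0$, and then $u=0$.

The space $L(E)$ is spanned by $1$, so $G$ is the only free orbit in $\Gamma$. Each nontrivial element of $G$ fixes at most one point of $\Gamma$, so $\Gamma$ is countable.

By (3.1) we have also shown that $L_1(S)=0$. Let $P=G_x$ with $x\in\Gamma$. Then (3.4) and Shapiro's lemma give $\operatorname{Tor}_1^{\mathbb CP}(\mathcal D_P,S)=0$. Therefore
$$\mathcal D_P\otimes_{\mathbb CP}B\to\mathcal D_P\otimes_{\mathbb CP}E_0=E_0$$
is injective. By (3.3), the $\mathbb CP$-module $S$ is thus a direct sum of copies of $\mathcal D_P/\mathbb CP$ and $\mathcal D_P$. Corollary 2.6, applied to $P$, gives $\operatorname{Tor}_1^{\mathbb CP}(\mathcal D_P,V\otimes S)=0$ for every $V$. So the left side of (3.4) always vanishes. ∎

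We summarize the section.

**Theorem 3.6.**

1. *For every $V$, the map $H_2(V\otimes\mathbb C\Gamma)\to H_2(V)$ is injective.*
2. *For every $V$, the composite*
$$H_1(V\otimes B)\to H_0(V\otimes E_0\otimes B)\to H_0(V\otimes E_0\otimes E_0)$$
*is injective. Here the first map is the connecting map of $0\to E_0\to E\to\mathbb C\to0$.*
3. *The maximal rigid subgroups of $G$ are the non-cyclic stabilizers of points of $\Gamma$, and every rigid subgroup lies in exactly one of them.*

*Proof.* Part (1) and the injectivity of the first map in (2) follow from Lemma 3.4. The second map is injective by Lemma 3.5.

For (3), we have $L_2(S)\cong L_1(B)=0$, so $L_1(\mathbb C\Gamma)=0$ by (3.1). This says that $b_1^{(2)}(G_x)=0$ for all $x\in\Gamma$. Conversely, if $P$ is rigid, then $H^0(P;W)=H^1(P;W)=0$ for every $\mathcal D$-space $W$. So $P$ fixes exactly one point $x\in E$ of augmentation $1$, and exactly one such point of $F$. Hence $\Delta x=x\otimes x$. Every rigid subgroup containing $P$ must fix the same point $x$. ∎

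## 4 Finiteness of the rigid subgroups

Fix a finite generating set of $G$, and a representative of each orbit in $\Gamma\setminus G$. For a $G$-set $\Gamma'$ with $G\subseteq\Gamma'\subseteq\Gamma$, let $K(\Gamma')$ be the following graph on the vertex set $\Gamma'$. Start with the Cayley graph, and add an edge from $g$ to $gx$ for each $g\in G$ and each representative $x\in\Gamma'$. This graph is connected, and $G$ acts freely on its edges. Its cycles, 1-chains and boundaries over $\mathbb C$ form an exact sequence
$$0\to Z(\Gamma')\to C_1(\Gamma')\to B(\Gamma')\to0,$$
where $B(\Gamma')=B\cap\mathbb C\Gamma'$.

We call $\Gamma'$ **large** if $H_2(V\otimes\mathbb C[\Gamma\setminus\Gamma'])=0$ for all $V$. For example, $\Gamma$ is large.

We use a theorem of Raynaud and Gruson [RG71, Part II, Sections 2.1–2.2]: a countably generated flat module $Z$ is projective if
$$H_0\Big(\big(\prod_kV_k\big)\otimes Z\Big)\to\prod_kH_0(V_k\otimes Z)$$
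is injective for every family of modules $V_k$.

**Lemma 4.1.** *If $\Gamma'$ is large, then $Z(\Gamma')$ is projective, and the maps $H_1(V\otimes B(\Gamma'))\to H_1(V\otimes B)$ and $L(Z(\Gamma'))\to L(C_1(\Gamma'))$ are injective.*

*Proof.* By dimension shifting, $H_n(V\otimes\mathbb C[\Gamma\setminus\Gamma'])=0$ for all $n\ge2$. So $H_n(V\otimes B(\Gamma'))$ embeds in $H_n(V\otimes B)$ for $n\ge1$. Lemma 3.3 gives $L_1(B(\Gamma'))=0$, and Lemma 3.4 shows that $Z(\Gamma')$ is flat.

Let $V=\prod_kV_k$, and suppose that $u\in H_0(V\otimes Z(\Gamma'))$ vanishes in each factor. Since $C_1(\Gamma')$ is free, $u$ vanishes in $H_0(V\otimes C_1(\Gamma'))$. So $u\in H_1(V\otimes B(\Gamma'))$. By Theorem 3.6(2), this group embeds naturally in a direct sum of copies of $T(V)$. Proposition 2.5(1) now gives $u=0$. ∎

Let $\Gamma_*$ consist of $G$ and the points of $\Gamma$ with non-cyclic stabilizer. It is large.

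**Theorem 4.2.** *The set $\Gamma_*$ has finitely many orbits, its stabilizers are finitely generated, and $Z(\Gamma_*)$ is finitely generated and projective.*

*Proof.* For large $\Gamma'$, choose a dual basis of $Z(\Gamma')$, so that $u=\sum_i\lambda_i(u)u_i$ for all $u\in Z(\Gamma')$. Each $\lambda_i$ extends $\mathcal D$-linearly to $L(Z(\Gamma'))$. Suppose that $G\subseteq\Gamma''\subseteq\Gamma'$ and that $\Gamma''$ has finitely many orbits. By Lemma 4.1, $Z(\Gamma'')$ spans a finite-dimensional subspace of $L(Z(\Gamma'))$. Therefore
$$\text{only finitely many }\lambda_i\text{ are nonzero on }Z(\Gamma'').\tag{4.1}$$

Apply (4.1) with $\Gamma'=\Gamma$ and $\Gamma''=G$. The corresponding $u_i$ lie in $Z(\Gamma_1)$ for some $\Gamma_1$ with finitely many orbits. So the inclusion $Z(G)\to Z(\Gamma_1)$ factors through the inclusion $Z(G)\to Z(\Gamma)$.

For any $\Gamma'$, the image of $H_2(V\otimes\mathbb C\Gamma')$ in $H_2(V)$ is the kernel of
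$$H_2(V)\to H_1(V\otimes B(\Gamma'))\subseteq H_0(V\otimes Z(\Gamma')),$$
and these maps are natural in $\Gamma'$. It follows that $H_2(V\otimes\mathbb C\Gamma_1)$ and $H_2(V\otimes\mathbb C\Gamma)$ have the same image in $H_2(V)$. By Theorem 3.6(1), $\Gamma_1$ is large.

Now let $\Gamma'$ be any large set with finitely many orbits. By (4.1), $Z(\Gamma')$ is finitely generated. So $B(\Gamma')$ is finitely presented, and hence so are $\mathbb C\Gamma'$ and its summands $\mathbb C[G/G_x]$. This means that $G_x$ is finitely generated for $x\in\Gamma'$.

It remains to show that $\Gamma_*\subseteq\Gamma_1$. Let $x\notin\Gamma_1$, let $P=G_x$, and let $I_P$ be the augmentation ideal of $\mathbb CP$. Then
$$R\otimes_{\mathbb CP}I_P\cong Z(\Gamma_1\cup Gx)/Z(\Gamma_1).$$
This module is finitely presented, and it is flat because $\Gamma_1$ is large. So it is projective, and its $\mathbb CP$-summand $I_P$ is projective too. A torsion-free group of cohomological dimension at most one over a field is free [Dun79]. Since $b_1^{(2)}(P)=0$, the group $P$ is cyclic. ∎

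## 5 Counting 2-cells

Choose finitely many circuits which generate $Z(\Gamma_*)$, and attach a free orbit of 2-cells to $K(\Gamma_*)$ along each of them. Call the resulting complex $K$. Each edge of $K$ lies on finitely many 2-cells.

Since $Z(\Gamma_*)$ is projective, the surjection $\partial:C_2(K)\to Z(\Gamma_*)$ has an equivariant section. Let $\pi$ be $\partial$ followed by this section, so that $\partial\pi=\partial$. Both $\partial$ and $\pi$ are finite matrices over $R$, so they also act on infinite chains and on chains with coefficients.

For $H\le G$, a possibly infinite chain $c$ is **$H$-periodic** if, for some $H'\le H$, it is $H'$-invariant and supported on finitely many $H'$-orbits. Finite chains are the case $H'=1$. We write $\|c\|_H$ for the number of $H$-orbits of cells which meet the support of $c$.

**Theorem 5.1.** *There is a constant $\kappa$ such that, for every subgroup $H\le G$ generated by $k$ elements and every $H$-periodic 2-chain $z$,*
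$$\|\pi z\|_H\le\kappa\,(k+\|\partial z\|_H).$$

### 5.1 The intersection form

Orient the cells invariantly, and fix orbit representatives for the edges and 2-cells. A chain with coefficients in a module $V$ is an equivariant function from cells to $V$, and
$$(\partial z)(e)=\sum_\sigma[\sigma:e]\,z(\sigma).$$
If $\rho$ is the translate of a representative by $g$, put $f(\rho)=g\in E$. For a 2-chain $z$, define a 1-chain with coefficients in $V\otimes E_0$ by
$$(z\cap f)(e)=\sum_\sigma[\sigma:e]\;z(\sigma)\otimes(f(\sigma)-f(e)).$$

Choose a matrix $\Pi$ over $\mathcal D$ whose kernel on 1-chains with coefficients in $\mathcal D$ is the image of $\partial$. The same then holds with coefficients in any $\mathcal D$-space. Choose also coordinates $\lambda_1,\dots,\lambda_m:E_0\to\mathcal D$, which identify $L(V\otimes E_0)$ with $T(V)^m$. Map $z\cap f$ to a chain with coefficients in $T(V)^m$ and apply $\Pi$. The result is a finite list of elements $\omega_i(z)\in T(V)$, natural in $V$.

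**Lemma 5.2.** *If $\partial z=0$ and all $\omega_i(z)=0$, then $\pi z=0$.*

*Proof.* The image of $z$ in $H_0(V\otimes Z(\Gamma_*))$ is a class $\zeta\in H_1(V\otimes B(\Gamma_*))$, and $\pi z$ is its image under the section. The connecting map sends $\zeta$ to the class of $z\cap f$ in $H_0(V\otimes E_0\otimes B(\Gamma_*))$.

By hypothesis, this class vanishes in $H_0(L(V\otimes E_0)\otimes B(\Gamma_*))$. So it vanishes in $H_0(L(V\otimes E_0)\otimes E_0)$, which equals $H_0(V\otimes E_0\otimes E_0)$ by Proposition 2.5(3). Lemma 4.1 and Theorem 3.6(2) give $\zeta=0$. ∎

### 5.2 A quantitative version

Let $G$ act on a probability space $\Omega$, preserving the measure. Let $\mathcal U_\Omega$ be the algebra of operators affiliated with the finite von Neumann algebra $L^\infty(\Omega)\rtimes G$. It contains $\mathcal D$. The **rank** $\operatorname{rk}y$ of $y\in\mathcal U_\Omega$ is the trace of its right support projection. Rank is subadditive and does not increase under multiplication on either side. The rank of a function is the measure of its support.

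Let $z$ be a 2-chain with coefficients in $L^\infty(\Omega)$. We regard $\omega_i(z)$ as an element of $\mathcal U_\Omega$, through $a[v]b\mapsto avb$. The rank of a chain is the sum of the ranks of its values on the orbit representatives. Put
$$\nu(z)=\operatorname{rk}\partial z+\sum_i\operatorname{rk}\omega_i(z).$$

**Lemma 5.3.** *There is a constant $\kappa_0$, independent of $\Omega$ and $z$, with $\operatorname{rk}\pi z\le\kappa_0\,\nu(z)$.*

*Proof.* Let $V=C_2(K)$, and let $\mathbf z$ be the chain with coefficients in $V$ given by $\mathbf z(\sigma)=\sigma$. Each $z$ is the image of $\mathbf z$ under a unique map $V\to L^\infty(\Omega)$. This map induces a bimodule map $\theta_z:T(V)\to\mathcal U_\Omega$. Let $J$ be the set of $y\in T(V)$ for which there is a constant $c_y$ with
$$\operatorname{rk}\theta_z(y)\le c_y\,\nu(z)\quad\text{for all }\Omega\text{ and }z.$$

Clearly $J$ is a sub-bimodule. We claim that it is homogeneous. Let $w=\sum_jw_j\in J$ be as in Definition 2.3. For $|\zeta|=1$, the algebra $L^\infty(\Omega)\rtimes(N\rtimes\langle t\rangle)$ has a trace-preserving automorphism which fixes $L^\infty(\Omega)\rtimes N$ and sends $t$ to $\zeta t$. It preserves the rank of affiliated operators, so $\sum_j\zeta^jw_j\in J$. Each $w_j$ is a linear combination of finitely many of these elements, which proves the claim.

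Let $V'=\{v:[v]\in J\}$, a submodule of $V$. By Lemma 2.4, $J$ maps to zero in $T(V/V')$. By definition, $J$ contains the $\omega_i(\mathbf z)$ and $V'$ contains the values of $\partial\mathbf z$. So Lemma 5.2 applies to the image of $\mathbf z$ with coefficients in $V/V'$. Hence the values of $\pi\mathbf z$ lie in $V'$, which is the assertion. ∎

### 5.3 Proof of Theorem 5.1

Let $H'\le H$ witness that $z$ is $H$-periodic, and let $0<\varepsilon<1$. Take
$$\Omega=\{0,1\}^{G/H}\times[0,1]^{G/H'},$$
with independent coordinates. The coordinates $p_s$, for $s\in G/H$, equal $1$ with probability $\varepsilon$. The coordinates $\gamma_{gH'}$ are uniform. For $c\in\{z,\pi z,\partial z\}$ put
$$c_s=p_s\sum_{gH'\subseteq s}\gamma_{gH'}\cdot gc,\qquad c_\Omega=\sum_{s\in G/H}c_s.$$
These sums are finite on each cell, and $c_\Omega$ is a chain with coefficients in $L^\infty(\Omega)$. The construction commutes with $\partial$ and $\pi$.

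There are exactly $\|c\|_H$ pairs $(\rho,s)$ with $\rho$ a representative and $c_s(\rho)\ne0$. Almost surely, $c_\Omega(\rho)$ is nonzero exactly when $p_s=1$ for one of the corresponding $s$. So, as $\varepsilon\to0$,
$$\operatorname{rk}c_\Omega=\varepsilon\|c\|_H+O(\varepsilon^2).\tag{5.1}$$

We now bound the ranks of the $\omega_i(z_\Omega)$. Fix one coordinate $\lambda$ of $E_0$. The projection $p_H$ commutes with $H$, so $h\mapsto p_H\lambda(h-1)$ is a cocycle on $H$. Its values have rank at most $\varepsilon$. Let $1-q$ be the join of the right supports of its values on $k$ generators. Then $\operatorname{rk}(1-q)\le k\varepsilon$, and $p_H\lambda(h-1)q=0$ for every $h\in H$. Consequently
$$\xi_s(\rho)=p_s\,\lambda(f(\rho)-g)\,q$$
does not depend on the choice of $g\in s$, and $\xi_{gs}(g\rho)=g\,\xi_s(\rho)$ for all $g\in G$.

Define $y(\sigma)=\sum_sz_s(\sigma)\xi_s(\sigma)$. This is a 2-chain with coefficients in $\mathcal U_\Omega$, where $G$ acts by left multiplication. Let $b$ be the $\lambda$-coordinate of $z_\Omega\cap f$, viewed in $\mathcal U_\Omega$. Then
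$$b(e)\,q=\sum_s\sum_\sigma[\sigma:e]\,z_s(\sigma)\big(\xi_s(\sigma)-\xi_s(e)\big)=(\partial y)(e)-\sum_s(\partial z)_s(e)\,\xi_s(e).$$
The matrix $\Pi$ kills $\partial y$. As $e$ runs over the representatives, the last sums have at most $\|\partial z\|_H$ nonzero terms in total, each of rank at most $\varepsilon$. Hence
$$\operatorname{rk}\omega_i(z_\Omega)\le\varepsilon\,(k+\|\partial z\|_H)$$
for every $i$. Insert this and (5.1) into Lemma 5.3, divide by $\varepsilon$, and let $\varepsilon\to0$. ∎

## 6 Hyperbolicity and quasiconvexity

We pass from counting to geometry by slicing chains. For the absolute case of Section 6.1 see [KK21, Proposition 4.1], and for fineness compare [MP16].

Let $\ell\geq1$ bound the perimeters of the 2-cells of $K$. Let $h$ be the distance in $K^{(1)}$ to some set of vertices. The **depth** of a cell is the minimum of $h$ on its vertices, and $c^{\le n}$ denotes the restriction of a chain $c$ to cells of depth at most $n$. The **$n$-th slice** of a 2-chain $z$ is the set of cells in its support whose depth lies in $(n-\ell,n]$. Each cell lies in at most $\ell$ slices. The chain
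$$\beta_n=\partial(z^{\le n})-(\partial z)^{\le n}$$
is supported on edges of depth greater than $n$ which lie on cells of the $n$-th slice.

### 6.1 Proof of Theorem 1.4

By Theorems 3.6(3) and 4.2, it remains to show that $K^{(1)}$ is fine and hyperbolic. By Theorem 5.1 with $H=1$, a 1-cycle supported on $t$ edges bounds a 2-chain supported on at most $\kappa t$ cells.

Fill a circuit of length $t$ in this way, and split the filling into components, where two cells are adjacent if they share an edge. The boundaries of the components are cycles with disjoint supports. So one component has the whole circuit as its boundary. Only finitely many connected sets of at most $\kappa t$ cells meet a given edge. Hence $K^{(1)}$ is fine.

Next consider a geodesic triangle of perimeter $t$, with a vertex $p$ on one side at distance $D$ from the other two sides. Fill its 1-cycle by a chain $z$ with $O(t)$ cells, and let $h$ be the distance to $p$. For $0\le n\le D-3$, the chain $(\partial z)^{\le n}$ is a geodesic segment of length $2n+2$. The support of $\beta_n$ connects the endpoints of this segment, so the $n$-th slice has at least $2n/\ell$ cells. Summing over $n$ gives $D=O(\sqrt t)$.

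By a theorem of Gromov (see [FS09]), there is $\varepsilon_0>0$ such that a geodesic space is hyperbolic if all triangles of sufficiently large perimeter $t$ are $\varepsilon_0t$-slim. So $K^{(1)}$ is hyperbolic. ∎

### 6.2 Proof of Theorem 1.5

Now $\Gamma_*=G$, so $K^{(1)}$ is the Cayley graph and $G$ is hyperbolic. Let $H$ be a finitely generated subgroup, and let $h$ be the distance to $H$. Choose $r$ so that any two elements of $H$ are joined by a path on which $h\le r$. There are finitely many $H$-orbits of edges of depth at most $r$. Constants below may depend on $H$.

**Lemma 6.1.** *For every $t$ there is $D_0$ such that $d(g,ug)>t$ whenever $h(g)\ge D_0$ and $1\ne u\in H$.*

*Proof.* Suppose $d(g,ug)\le t$. Let $\alpha$ be the sum of the $\langle u\rangle$-translates of a geodesic from $g$ to $ug$. Define $\alpha_0$ in the same way from a path from $1$ to $u$ on which $h\le r$.

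These two paths, a path from $1$ to $g$, and its $u$-translate form a loop. Fill the loop, sum over $\langle u\rangle$, and apply $\pi$. We get a chain $z$ with $\partial z=\alpha-\alpha_0$, which is $\langle u\rangle$-invariant and supported on finitely many $\langle u\rangle$-orbits. By Theorem 5.1, $\|z\|_H$ is bounded in terms of $t$.

The function $h$ is $H$-invariant, so boundedly many slices of $z$ are nonempty. If $h(g)$ is large, the $n$-th slice is therefore empty for some $n$ with $r\le n<h(g)-t$. Then $\partial(z^{\le n})=-\alpha_0$. So the loop defined by $\alpha_0$ is zero in $H_1(\langle u\rangle\backslash K;\mathbb C)$. This is impossible, since the loop maps to a generator of the infinite cyclic deck group. ∎

Let $\gamma$ be a geodesic with endpoints in $H$. Let $p$ be a vertex where $h$ attains its maximum $D$ on the vertices of $\gamma$. We assume that $D$ is large and derive a contradiction.

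Let $p_-$ and $p_+$ be the points of $\gamma$ at distance $2D$ from $p$ on either side, or the endpoints of $\gamma$ if these come first. Join $p_\pm$ to $H$ by shortest paths $\eta_\pm$. Each has length at most $D$, and is trivial if $p_\pm$ is an endpoint. Together with the segment $[p_-,p_+]$ they form a path $\gamma'$ of length at most $6D$.

Close $\gamma'$ by a path on which $h\le r$. By Theorem 5.1, this loop has a finite filling $z$ with $\|z\|_H=O(D)$. So for some $n\in[D/4,D/2]$, the $n$-th slice meets boundedly many $H$-orbits. Thus $\|\beta_n\|_H\le t$, with $t$ independent of $D$. Every vertex in the support of $\beta_n$ satisfies
$$D/4<h\le D/2+\ell.$$

Let $e$ be an edge of $\gamma$ at $p$. Removing $e$ splits $\gamma'$ into two paths $\gamma'_-$ and $\gamma'_+$. Consider vertices $v_\pm\in\gamma'_\pm$. If one of them lies on a nontrivial $\eta_\pm$, then $d(v_-,v_+)\ge D$, because $\gamma$ is geodesic. If both lie on $\gamma$, they are distinct and $d(v_-,v_+)\ge2D-h(v_-)-h(v_+)$. Hence the two paths are disjoint, and any path between them in the support of $\beta_n$ has length at least $D-2\ell$.

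Such a path exists. The finite cycle
$$\partial(z-z^{\le n})=\partial z-(\partial z)^{\le n}-\beta_n$$
is supported on edges of $\gamma'$ and of $\beta_n$, and it contains $e$. So its support connects the endpoints of $e$ without using $e$. A shortest path from $\gamma'_-$ to $\gamma'_+$ in this support which avoids $e$ is embedded, and uses only edges of $\beta_n$.

The vertices of this path lie in at most $2t$ orbits of $H$. So two of its first $2t+1$ vertices differ by a nontrivial element of $H$. For large $D$ this contradicts Lemma 6.1. Hence $D$ is bounded, and $H$ is quasiconvex. ∎

## 7 Nonpositive and negative immersions

We use two standard facts about folding [LW20, Section 4]. First, a map from a finite connected 2-complex to $X$ factors as a surjective, $\pi_1$-surjective map followed by an immersion. Second, an immersion $Y_0\looparrowright X$ of a finite connected complex extends to a sequence
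$$Y_0\looparrowright Y_1\looparrowright\cdots\looparrowright X$$
of finite connected complexes, in which the maps $\pi_1Y_i\to\pi_1Y_{i+1}$ are onto and the direct limit is the image of $\pi_1Y_0$ in $\pi_1X$.

**Lemma 7.1.** *If $X$ has negative immersions, then $\pi_1X$ is locally indicable, has no finitely generated rigid subgroup, and has cohomological dimension at most $2$.*

*Proof.* Let $Y\looparrowright X$ be finite and connected. Repeatedly collapse free faces, and split along edges which lie on no 2-cell. This shows that $Y$ is homotopy equivalent to a wedge of circles and of complexes as in Definition 1.1. Therefore
$$\pi_1Y\text{ is trivial, is infinite cyclic, or has a presentation of deficiency at least }2.\tag{7.1}$$

Write a finitely generated $H\le\pi_1X$ as $\varinjlim\pi_1Y_i$. If $H\ne1$, then (7.1) gives $H_1(\pi_1Y_i;\mathbb Q)\ne0$ for all $i$. A direct limit of surjections between nonzero finite-dimensional spaces is nonzero, so $H_1(H;\mathbb Q)\ne0$. This proves local indicability. If $H$ is not cyclic, every $\pi_1Y_i$ has deficiency at least $2$, so $H_1(\pi_1Y_i;\mathcal D_H)\ne0$. The same limit argument gives $b_1^{(2)}(H)>0$.

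For the last claim, we show that if $\pi_2X\ne0$, then some 2-cell can be deleted without changing $\pi_1X$. Subcomplexes inherit Definition 1.1, so repeating this step ends with an aspherical complex.

Apply the second folding fact to a finite connected subcomplex of the universal cover which carries a nonzero 2-cycle. This gives a finite simply connected $Y\looparrowright X$ for which $\pi_2Y\to\pi_2X$ is nonzero. Choose such a $Y$ with the fewest cells. Then all its edges are internal.

Suppose that two vertices of $Y$ have the same image in $X$. Identify them and fold. The resulting immersed complex $Y'$ has fewer cells, only internal edges and a cyclic fundamental group, and $\pi_2Y'\to\pi_2X$ is nonzero. So $\chi(Y')\ge0$, and $Y'$ is not homotopy equivalent to a circle. By Definition 1.1 it is simply connected, contrary to minimality.

Hence $Y$ is a subcomplex of $X$. Let $\sigma$ be a 2-cell in the support of a 2-cycle of $Y$. Then $H_1(Y\setminus\sigma;\mathbb Q)=0$, so $Y\setminus\sigma$ is simply connected by (7.1). Thus deleting $\sigma$ does not change $\pi_1X$. ∎

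*Proof of Theorem 1.6.* Combine Lemma 7.1 with Theorem 1.5. ∎

*Proof of Corollary 1.7.* If $b_1^{(2)}(G)>0$, every rigid subgroup is proper, and Theorem 1.4 applies. A complex $X$ with nonpositive immersions has a locally indicable fundamental group, and is aspherical unless it is simply connected ([Wis22], [JL25, Section 2]). If $\chi(X)<0$, then $X$ is not simply connected and $b_1^{(2)}(\pi_1X)\ge-\chi(X)>0$. ∎
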